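\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\EQ{\mathbb{E}_{\mathbb{Q}}}
\def\sA{\mathcal{A}}
\def\sC{\mathcal{C}}
\def\sD{\mathcal{D}}
\def\sF{\mathcal{F}}
\def\sI{\mathcal{I}}
\def\sR{\mathcal{R}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\rd{\,\mathrm{d}}
\def\id{\mathbf{1}}
\def\hG{\widehat{G}}
\def\hU{\widehat{U}}
\def\by{\mathbf{y}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
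{\large\bf Extended states of the Anderson model on nonamenable graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent\textbf{Abstract} Let $\Gamma$ be a connected infinite graph of bounded degree, $\Delta$ its Laplacian and $E_0$ the bottom of the spectrum of $-\Delta$, so that $E_0>0$ exactly when $\Gamma$ is nonamenable. Let $V$ be an i.i.d.\ potential whose law lies in a class containing the Gaussian and Cauchy laws. We prove that, for every compact interval $I\subset(0,E_0)$ and all small $\lambda>0$, the operator $-\Delta+\lambda V$ almost surely has purely absolutely continuous spectrum in $I$, with spectral measures equivalent to Lebesgue measure there. No symmetry, hyperbolicity or tree structure is assumed, and the threshold for $\lambda$ depends on $\Gamma$ only through $E_0$ and the maximal degree. Negative energies are localized, so on every nonamenable graph there is a mobility edge at $0$ in the weak disorder limit. This extends a theorem of Aizenman and Warzel for regular trees. The main estimate is a uniform bound on an inverse moment of the imaginary part of the Green function.

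\tableofcontents

\section{Introduction and main results}
\label{s:intro}

Let $\Gamma$ be a connected infinite graph with all degrees at most $d_*$. We use the same letter for its vertex set. Write $\Delta\varphi(x)=\sum_{y\sim x}(\varphi(y)-\varphi(x))$, and let $V=(V_x)_{x\in\Gamma}$ be i.i.d.\ real random variables. The \emph{Anderson model} with disorder strength $\lambda>0$ is the random self-adjoint operator
\[
H_\lambda=-\Delta+\lambda V\qquad\text{on }\ell^2(\Gamma).
\]
Its spectrum in an interval $I$ is \emph{purely absolutely continuous}, respectively \emph{pure point}, if the spectral measure $\mu_x$ of every $\delta_x$ is of that type on $I$. The two cases correspond to extended and to localized states. Put $E_0=\inf\sigma(-\Delta)$. By Dodziuk~\cite{D84}, $E_0>0$ if and only if $\Gamma$ is \emph{nonamenable}, meaning that the boundary of a finite set is always at least a fixed fraction of its size.

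The basic question is whether extended states exist for small positive $\lambda$. Localization can be proved on arbitrary graphs of bounded degree, for instance by the fractional moment method~\cite{AM93}. Proofs of absolute continuity, by contrast, have been tied to particular graphs.

The best understood case is the $(q+1)$-regular tree with $q\ge2$, where $E_0=(\sqrt q-1)^2$. Klein~\cite{K98} proved that the absolutely continuous spectrum of $-\Delta$ is stable under weak disorder; other proofs are in~\cite{ASW06,FHS07,JLW26,JL26}. Aizenman and Warzel then discovered that an unbounded potential also creates extended states below $E_0$, through rare resonances between distant vertices. We recall their result together with the matching localization theorem of Aizenman.

\begin{thmA}[Aizenman~\cite{A94}, Aizenman and Warzel~\cite{AW13}]
Let $\Gamma$ be a regular tree of degree at least $3$ and let $V_x$ be Gaussian or Cauchy. If $I\subset(0,E_0)$ is a nondegenerate compact interval, then for small $\lambda$ the operator $H_\lambda$ almost surely has absolutely continuous spectrum in $I$. In the Cauchy case the spectrum in $I$ is purely absolutely continuous. If $I\subset(-\infty,0)$ is a compact interval, then for small $\lambda$ the spectrum in $I$ is almost surely pure point.
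\end{thmA}

For trees this picture has since been sharpened by Aggarwal and Lopatto~\cite{AL25} at large degree and by Drogin and Smart~\cite{DS25} at weak disorder. Klein's theorem has been extended to Bethe strips~\cite{KS12} and to trees of finite cone type~\cite{KLW12}. These arguments use the recursion satisfied by the Green function on a tree. Aizenman and Warzel suggested in~\cite[\S2.5]{AW13} that their mechanism may apply to hyperbolic graphs with loops, and in~\cite{AW16} they gave an abstract resonance criterion on general graphs. Sadel~\cite{S13} also expected the results for trees to hold on much more general hyperbolic graphs, and numerical work on hyperbolic lattices supports this~\cite{CMB24}.

Two recent preprints treat graphs that are not tree-like. Becker and Oltman~\cite{BO26} consider the hyperbolic square lattice. They obtain absolutely continuous spectrum on a set of energies of positive measure at weak disorder, and on intervals for truncated Cauchy laws and certain perturbations of them. The preprint~\cite{O26} proves absolute continuity on an interval for uniform potentials on $\Z^d$, $d\ge3$. We know of no result in the literature that covers all nonamenable graphs, or even all nonamenable Cayley graphs.

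Our approach comes from branching random walks. If the underlying walk has spectral radius $\rho<1$, a branching random walk with mean offspring $r\in(1,\rho^{-1})$ survives but is transient~\cite{BP94}. Sidoravicius, Wang and Xiang~\cite{SWX23} determined the size of its trace on hyperbolic groups from two facts about the weighted Green function $\sum_m r^mp_m(x,y)$. Its sums over spheres grow exponentially, which gives the first moment of the number of visited points. It is nevertheless square summable, which controls the second moment. After a change of variable, the energy window $(0,E_0)$ is exactly the window $1<r<\rho^{-1}$. We apply the same two facts with resonant vertices in place of visited points.

To state the results, assume that $V_x$ has a density $f$ such that, for some $a>0$ and $C_0<\infty$,
\begin{equation}
\label{e:law}
C_0^{-1}\exp(-|v|^a)\le f(v)\le C_0(1+|v|)^{-1-10a},\qquad v\in\R .
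\end{equation}
Gaussian laws satisfy this with $a=3$, and Cauchy laws with $a=1/10$.

\begin{thm}
\label{T:main}
Let $\Gamma$ be a connected infinite graph with degrees at most $d_*$, and assume~\eqref{e:law}.
\begin{enumerate}[(i)]
\item Suppose that $\Gamma$ is nonamenable and let $I\subset(0,E_0)$ be a compact interval. There is $\lambda_0=\lambda_0(d_*,E_0,I,f)>0$ such that, for $0<\lambda<\lambda_0$, almost surely every $\mu_x$ is equivalent to Lebesgue measure on $I$. In particular the spectrum of $H_\lambda$ in $I$ is purely absolutely continuous, and it fills $I$ if $I$ is nondegenerate.
\item For every $\varepsilon>0$ and all small enough $\lambda>0$, the spectrum of $H_\lambda$ in $(-\infty,-\varepsilon)$ is almost surely pure point.
\end{enumerate}
\end{thm}

Part (ii) is Aizenman's theorem~\cite{A94} in our setting, and is included to show that the endpoint $0$ in (i) is sharp. Part (i) follows from a quantitative statement. Let $P$ be a symmetric irreducible stochastic matrix on a countable set $\Gamma$, all of whose nonzero entries are at least $\kappa>0$, and let $\rho=\|P\|_{\ell^2\to\ell^2}$. For a real potential $U$ and $\im z>0$, write $G(x,y;z)$ for the matrix entries of $(z-P-U)^{-1}$.

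\begin{thm}
\label{T:quant}
Let $a,\alpha>0$ and suppose that $\rho+10\alpha<1-10\alpha$. There is $n_0=n_0(\kappa,\alpha,a)$ with the following property. Let $n\ge n_0$ be an integer and let $(U_x)_{x\in\Gamma}$ be independent, with densities $f_x$ satisfying
\begin{equation}
\label{e:dens}
\e^{-\sqrt n}\,\id_{\{|v|\le4\}}\le f_x(v)\le \e^{\sqrt n}\,\id_{\{|v|\le\alpha\}}+n^{-3}(1+|v|)^{-1-a}.
\end{equation}
Then for all $x\in\Gamma$, $E\in[\rho+10\alpha,1-10\alpha]$ and $0<\eta\le\e^{-n^2}$,
\begin{equation}
\label{e:inverse}
\E\left[\,|\im G(x,x;E+\ii\eta)|^{-1/n}\right]\le \e^{2\alpha}\alpha^{-1}\kappa^{-6}.
\end{equation}
Moreover, almost surely the spectral measure of every $\delta_x$ for $P+U$ is equivalent to Lebesgue measure on $(\rho+10\alpha,1-10\alpha)$.
\end{thm}

\begin{remark}
\begin{enumerate}[(i)]
\item Theorem~\ref{T:main} applies to all nonamenable Cayley graphs, to nonunimodular transitive graphs and to the regular tilings of hyperbolic spaces. It applies equally to graphs without symmetry, such as any tree with degrees between $3$ and $d_*$.
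\item The two parts together characterize nonamenability. A connected infinite graph of bounded degree is nonamenable if and only if some compact interval lying strictly below $\sigma(-\Delta)$ carries absolutely continuous spectrum of $H_\lambda$ for all small $\lambda$.
\item Condition~\eqref{e:dens} allows bounded potentials, for example narrow Gaussian or Cauchy laws truncated to $[-4,4]$. It does not allow the uniform law on a short interval, for which the spectrum does not reach these energies. Nothing is proved here about energies $E\ge E_0$.
\end{enumerate}
\end{remark}

We have not determined the speed of the extended states, and expect the following.

\begin{conj}
In the setting of Theorem~\ref{T:main}(i), with $I$ nondegenerate, the state $\id_I(H_\lambda)\delta_x$ spreads ballistically: the time average over $[0,T]$ of its mean square distance from $x$ is of order $T^2$.
\end{conj}

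On regular trees, ballistic transport in the absolutely continuous spectrum is proved in~\cite{AW12}.

\bigskip

The proof of Theorem~\ref{T:quant} has four ingredients. Write $Y_x=|\im G(x,x)|$.
\begin{enumerate}[(1)]
\item We fix a vertex $o$ and bias the disorder by $Y_o^{-1/n}$, which favours the configurations we want to rule out. The biased measure is not a product, but its one-site conditional densities are almost as regular as the original ones, and our estimates need nothing more. Inverse moments of $Y_x$ were used on trees in~\cite{FHS07,AW12}. The bias replaces the independence of subtrees available there.
\item With high probability, $|G(o,x)|$ exceeds the heat kernel $p_n(o,x)$ by an exponential factor. At the same time the fractional moments of $G$ are dominated by a kernel that is bounded on $\ell^2$. These are our versions of the two facts from~\cite{SWX23}. The exact growth rate, for which~\cite{SWX23} uses Ancona's inequalities, is not needed, and so hyperbolicity plays no role. The proof uses the expansion of~\cite{AM93,A94}, but sums it in $\ell^2$ instead of $\ell^1$, in the spirit of Hutchcroft's treatment of percolation~\cite{H19}.
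\item Suppose that $Y_o$ is tiny and that $Y_x$ is not much smaller. Following~\cite{AW13}, we tune $U_x$ to a resonance, after which almost all of the vector $G\delta_o$ passes through $x$. A second moment estimate shows that few vertices can have this property at once. Hence $Y_x$ is much smaller than $Y_o$ for most $x$ drawn from $p_n(o,\cdot)$.
\item It follows that the bounded function $x\mapsto\E[Y_x^{-1/n}]$ is strictly subharmonic for $P^n$ wherever it is large. The maximum principle gives~\eqref{e:inverse}.
\end{enumerate}

The letters $c$ and $C$ stand for positive constants that depend only on $\kappa,\alpha,a$ and may vary between occurrences. The integer $n$ is always assumed large in terms of these three parameters. Notation and the biased measures are introduced in \S\ref{s:pre}. Steps (2) and (3) occupy \S\ref{s:green} and \S\ref{s:res}, and both theorems are proved in \S\ref{s:type}.

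\section{Preliminaries}
\label{s:pre}

Until the end of \S\ref{s:max} we work under the assumptions of Theorem~\ref{T:quant}. We fix $z=E+\ii\eta$ as in that theorem, omit it from the notation, and set
\[
\theta=1/n,\qquad s=1-4\theta,\qquad b=\e^{\sqrt n}.
\]

\subsection{Random walks on nonamenable graphs}

For a walk $\omega=(\omega_0,\dots,\omega_m)$, $m\ge0$, put $P(\omega)=\prod_{j=1}^mP(\omega_{j-1},\omega_j)$. Let $p_m(x,y)=P^m(x,y)$, and let $d(x,y)$ be the least $m$ with $p_m(x,y)>0$. Since $\rho\le1-20\alpha$,
\begin{equation}
\label{e:heat}
\kappa^m\le p_m(x,y)\le\rho^m\le\e^{-20\alpha m}\qquad\text{whenever }p_m(x,y)>0 .
\end{equation}
In particular $\kappa\le\e^{-20\alpha}$. We will use the weighted Green function
\[
K=\sum_{m\ge0}(\rho+5\alpha)^{-m-1}P^m .
\]
It is symmetric, $KP\le K$ entrywise, and $\|K\|\le(5\alpha)^{-1}$. Hence for every finite $A\subset\Gamma$,
\begin{equation}
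\label{e:Kbound}
\sum_{x,y\in A}K(x,y)\le C|A| .
\end{equation}

\subsection{Green functions of the Anderson model}

Let $H=P+U$. For $\Lambda\subset\Gamma$, let $G_\Lambda$ be the resolvent at $z$ of the restriction of $H$ to $\ell^2(\Lambda)$, extended by zero. Its kernel is symmetric. If finite sets $\Lambda_j$ increase to $\Lambda$, then $G_{\Lambda_j}\to G_\Lambda$ strongly, because the finitely supported functions form a core. We write $G$, $G^x$ and $G^{xy}$ when $\Lambda$ is $\Gamma$, $\Gamma\setminus\{x\}$ and $\Gamma\setminus\{x,y\}$, respectively. Let $\sF_y$ be the $\sigma$-algebra generated by $(U_w)_{w\ne y}$.

For $w\in\Lambda$ and finite $B\subset\Lambda$, solving the equation for $G_\Lambda\delta_w$ on $\Lambda\setminus B$ gives
\begin{equation}
\label{e:remove}
G_\Lambda\delta_w=G_{\Lambda\setminus B}\delta_w+\sum_{y\in B}G_\Lambda(w,y)\left(\delta_y+G_{\Lambda\setminus B}P\delta_y\right).
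\end{equation}
The case $B=\{y\}$, together with the equation at $y$, yields
\begin{equation}
\label{e:rankone}
G_\Lambda(y,y)=\frac1{\zeta-U_y},\qquad
G_\Lambda(w,w')=G_{\Lambda\setminus\{y\}}(w,w')+\frac{g(w)g(w')}{\zeta-U_y},
\end{equation}
where $g=\delta_y+G_{\Lambda\setminus\{y\}}P\delta_y$ and $\zeta=z-P(y,y)-(PG_{\Lambda\setminus\{y\}}P)(y,y)$ are $\sF_y$-measurable. When $\Lambda=\Gamma$ we denote them by $g_y$ and $\zeta_y$. Thus $g_y=G\delta_y/G(y,y)$. Put
\[
\phi_x=G\delta_x,\qquad W_x=\|\phi_x\|,\qquad Y_x=|\im G(x,x)| .
\]
The resolvent identity and~\eqref{e:rankone} give
\begin{equation}
\label{e:ward}
Y_x=\eta W_x^2=|G(x,x)|^2\im\zeta_x .
\end{equation}
With $\phi_o^x=G^x\delta_o$ and $\phi_o^{xy}=G^{xy}\delta_o$, we also have
\begin{equation}
\label{e:through}
\phi_o=\phi_o^x+G(o,x)\,g_x,\qquad G(o,x)=g_x(o)G(x,x)=\frac{g_x(o)}{\zeta_x-U_x}.
\end{equation}
One may think of $G(o,x)g_x$ as the part of $\phi_o$ that passes through $x$.

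\subsection{Biased measures}

Define $u(x)=\E[Y_x^{-\theta}]$. Since $1=\langle(\bar z-H)\delta_x,\phi_x\rangle\le(3+|U_x|)W_x$, condition~\eqref{e:dens} implies
\begin{equation}
\label{e:apriori}
\sup_{x}u(x)\le C\eta^{-\theta}<\infty .
\end{equation}
Fix $o\in\Gamma$ and define a probability measure $\Q=\Q_o$ by
\[
\rd\Q=u(o)^{-1}\,Y_o^{-\theta}\rd\P .
\]
All the estimates below are uniform in $o$.

\begin{lemm}
\label{L:tilt}
Let $y\in\Gamma$ and let $\xi$ be an $\sF_y$-measurable complex random variable. Then
\begin{gather}
\Q\left(|U_y-\xi|\le t\mid\sF_y\right)\le Cbt\qquad\text{for all }t\ge\kappa^n,\label{e:small}\\
\EQ\left[\id_{\{|U_y|>\alpha\}}\max\{1,|U_y-\xi|^{-s}\}\mid\sF_y\right]\le Cn^{-2}.\label{e:bad}
\end{gather}
\end{lemm}

\begin{proof}
Condition on $\sF_y$ and write $v=U_y$. By~\eqref{e:through},
\[
(\zeta_y-v)\phi_o=(\zeta_y-v)\phi_o^y+g_y(o)g_y .
\]
The squared norm of this vector is a positive polynomial in $v\in\R$ of degree $0$ or $2$. For $\zeta\in\C$ put $\ell_\zeta(v)=|v-\zeta|/\max\{1,|\zeta|\}$, and put $\ell_\infty=1$. Then $Y_o^{-\theta}$ is proportional to $h=(\ell_{\zeta_y}/\ell_{\zeta'})^{2\theta}$ for some $\zeta'\in\C\cup\{\infty\}$. The conditional density of $U_y$ under $\Q$ is therefore $\tilde f=f_yh/\int f_yh$.

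The triangle inequality gives
\[
\frac{\min\{1,|v-\zeta|\}}{1+|v|}\le\ell_\zeta(v)\le1+|v| .
\]
By~\eqref{e:dens}, the set where $|v|\le\alpha$ and $|v-\zeta_y|\ge\e^{-n}$ has $f_y$-mass at least $1/2$. On this set $h\ge(\e^{-n}/4)^{2/n}\ge c$. Hence $\int f_yh\ge c$, and
\begin{equation}
\label{e:tildef}
\tilde f(v)\le Cf_y(v)(1+|v|)^{4\theta}\max\{1,|v-\zeta'|^{-2\theta}\}.
\end{equation}

We have $f_y(v)(1+|v|)^{4\theta}\le Cb$. So the probability in~\eqref{e:small} is at most $Cb(t+t^{1-2\theta})$, and $t^{-2\theta}\le\kappa^{-2}$ for $t\ge\kappa^n$. This proves~\eqref{e:small}. Since $s+2\theta=1-2\theta$ and $4\theta\le a/2$, the left side of~\eqref{e:bad} is at most
\[
Cn^{-3}\int(1+|v|)^{-1-a/2}\max\left\{1,\,|v-\xi|^{-1+2\theta},\,|v-\zeta'|^{-1+2\theta}\right\}\rd v .
\]
The integral is at most $C+2n$, because $\int_{-1}^1|v|^{-1+2\theta}\rd v=n$.
\end{proof}

The next lemma gives a crude comparison between $W_x$ and $W_o$.

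\begin{lemm}
\label{L:crude}
For every $x\in\Gamma$, $\ \Q\left(|G(o,x)|\,W_x>\kappa^{-n}W_o\right)\le Cb\kappa^n$.
\end{lemm}

\begin{proof}
Condition on $\sF_x$ and write $v=U_x$. Projecting~\eqref{e:through} onto $g_x$ gives
\[
W_o\ge\left|A+\frac{B}{\zeta_x-v}\right|,\qquad\text{while}\qquad|G(o,x)|\,W_x=\frac{|B|}{|\zeta_x-v|^2}.
\]
Here $A$ and $B=g_x(o)\|g_x\|$ are $\sF_x$-measurable. If $A\ne0$, put $\xi=\zeta_x+B/A$. Then
\[
\frac{|G(o,x)|\,W_x}{W_o}\le\frac{|\xi-\zeta_x|}{|\zeta_x-v|\,|\xi-v|}\le\frac1{|\zeta_x-v|}+\frac1{|\xi-v|}.
\]
If $A=0$, the left side is at most $|\zeta_x-v|^{-1}$. The event in the lemma thus forces $v$ to lie within $2\kappa^n$ of one of two $\sF_x$-measurable points, and~\eqref{e:small} applies.
\end{proof}

\section{Growth for disordered Green functions}
\label{s:green}

Let $D=\{y:|U_y|>\alpha\}$ and $\hU_y=U_y\id_{\{y\notin D\}}$. For $0\le t\le4\alpha$ define
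\begin{equation}
\label{e:hatG}
\hG_t(x,y)=(E-t-P-\hU)^{-1}(x,y)=\sum_{\omega:\,x\to y}P(\omega)\prod_{j}\frac1{E-t-\hU_{\omega_j}},
\end{equation}
where the product runs over all $m+1$ positions of a walk with $m$ steps. Put $\hG=\hG_0$. Since $\rho+9\alpha\le E-\hU_y\le1-9\alpha$, we have
\begin{equation}
\label{e:hatbounds}
\max\left\{\kappa^{d(x,y)},\ \e^{9\alpha n}p_n(x,y)\right\}\le\hG(x,y)\le\hG_t(x,y)\le K(x,y)\le C .
\end{equation}
So $\hG(o,\cdot)$ has exponentially large mass on the ball of radius $n$, although $\hG$ is bounded on $\ell^2$. We show that the true Green function inherits both properties.

\begin{thm}
\label{T:green}
\begin{enumerate}[(i)]
\item If $d(x,y)\le n$, then $\Q\big(|G(x,y)-\hG(x,y)|>\tfrac12\hG(x,y)\big)\le C/n$.
\item For all $\Lambda\subset\Gamma$ and $x,y\in\Gamma$, we have $\EQ\left[|G_\Lambda(x,y)|^s\right]\le CK(x,y)$.
\end{enumerate}
\end{thm}

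The proof needs two deterministic lemmas. Put $t_0=4\theta\log(1/\kappa)$ and $t_1=t_0+\theta$. Both are less than $4\alpha$ for large $n$.

\begin{lemm}
\label{L:positive}
The following hold for every potential $U$.
\begin{enumerate}[(i)]
\item Changing $U$ at one vertex changes $\hG(x,y)$ by at most a factor $C$.
\item $\hG(x,y)^s\le\hG_{t_0}(x,y)$.
\item $\sum_{k\ge0}\theta^k(\hG_{t_0})^{k+1}=\hG_{t_1}$, where the powers are operator powers.
\item If $d(x,y)\le n$, then $\hG_{t_1}(x,y)\le C\hG(x,y)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Cut the walks in~\eqref{e:hatG} at their first and last visits to a vertex $w$. This gives $\hG(x,y)=A+B\hG(w,w)$, with $A,B\ge0$ not depending on $U_w$. Since $1\le\hG(w,w)\le C$, (i) follows.

By~\eqref{e:hatbounds}, $\hG(x,y)^s\le\e^{t_0d(x,y)}\hG(x,y)$. Since $E-\hU_w\le1$, passing from $t=0$ to $t=t_0$ multiplies each factor in the product in~\eqref{e:hatG} by at least $\e^{t_0}$. Each walk has more than $d(x,y)$ such factors, which proves (ii). Statement (iii) is the Neumann series for the resolvent.

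Finally, $t\mapsto\hG_t(x,y)$ is a sum of log-convex functions and hence log-convex. By~\eqref{e:hatbounds},
\[
\frac{\hG_{t_1}(x,y)}{\hG(x,y)}\le\left(\frac{\hG_{4\alpha}(x,y)}{\hG(x,y)}\right)^{t_1/(4\alpha)}\le(C\kappa^{-n})^{C/n},
\]
and the right side is bounded.
\end{proof}

For a sequence $\by=(y_1,\dots,y_k)$ of distinct vertices, define
\[
L_\by(w,w')=\sum_{\omega}P(\omega)\prod_{j:\,\omega_j\notin\by}\frac1{E-\hU_{\omega_j}},
\]
where the sum is over walks $(\omega_0,\dots,\omega_m)$ from $w$ to $w'$, $m\ge0$, with $\omega_j\notin\by$ for $0<j<m$. This quantity does not depend on $U_{y_1},\dots,U_{y_k}$. The following is a form of the self-avoiding walk expansion; see~\cite[Chapter 6]{AW15}. Its proof uses only $\eta>0$ and $E-\alpha>\rho$.

\begin{lemm}
\label{L:saw}
Let $\Lambda$ be finite and $x,y\in\Lambda$. Write $y_0=x$, $y_{k+1}=y$ and $\Lambda_i=\Lambda\setminus\{y_1,\dots,y_{i-1}\}$. Then
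\[
|G_\Lambda(x,y)-G_{\Lambda\setminus D}(x,y)|\le\sum_{k\ge1}\sum_{\by}\ \prod_{i=0}^kL_\by(y_i,y_{i+1})\prod_{i=1}^k\id_{\{y_i\in D\}}|G_{\Lambda_i}(y_i,y_i)|,
\]
where $\by$ ranges over sequences of $k$ distinct vertices of $\Lambda$.
\end{lemm}

\begin{proof}
Put $B=\Lambda\cap D$, $\Lambda'=\Lambda\setminus D$ and $S=P+PG_{\Lambda'}P$. For $B'\subset B$, let $M_{B'}$ be the restriction of $z-U-S$ to $B'$. By the Schur complement formula, $M_{B'}^{-1}$ is the restriction of $G_{\Lambda'\cup B'}$ to $B'$, and
\[
G_\Lambda=G_{\Lambda'}+(1+G_{\Lambda'}P)\,\id_BM_B^{-1}\id_B\,(1+PG_{\Lambda'}).
\]
For distinct $w,w'\in B'$, the same formula gives
\[
M_{B'}^{-1}(w,w')=M_{B'}^{-1}(w,w)\sum_{w''\in B'\setminus\{w\}}S(w,w'')\,M_{B'\setminus\{w\}}^{-1}(w'',w').
\]
Iterating this identity, we write $G_\Lambda(x,y)-G_{\Lambda'}(x,y)$ as the sum, over sequences $\by$ of distinct points of $B$, of
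\[
(1+G_{\Lambda'}P)(x,y_1)\ \prod_{i=1}^kG_{\Lambda_i}(y_i,y_i)\ \prod_{i=1}^{k-1}S(y_i,y_{i+1})\ (1+PG_{\Lambda'})(y_k,y).
\]
On $\Lambda'$ we have $|z-U_w|\ge E-\hU_w\ge E-\alpha>\rho$. Hence $G_{\Lambda'}$ is an absolutely convergent sum over walks in $\Lambda'$, and these walks avoid $\by$. Each factor joining $y_i$ to $y_{i+1}$, $0\le i\le k$, is therefore bounded in modulus by $L_\by(y_i,y_{i+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:green}]
Let $\Phi$ be a bounded positive function of $U$ that changes by at most a factor $C$ when one coordinate changes. We claim that for every $\Lambda\subset\Gamma$,
\begin{equation}
\label{e:fmm}
\EQ\left[\Phi\,|G_\Lambda(x,y)-G_{\Lambda\setminus D}(x,y)|^s\right]\le\frac Cn\,\EQ\left[\Phi\,\hG_{t_1}(x,y)\right].
\end{equation}
By Fatou's lemma we may assume that $\Lambda$ is finite. Raise the bound of Lemma~\ref{L:saw} to the power $s$ term by term, and fix $\by$. By~\eqref{e:rankone}, $G_{\Lambda_i}(y_i,y_i)=(\xi_i-U_{y_i})^{-1}$, where $\xi_i$ does not depend on $U_{y_1},\dots,U_{y_i}$.

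Apart from $\Phi$, the only factor that depends on $U_{y_1}$ is $\id_{\{y_1\in D\}}|\xi_1-U_{y_1}|^{-s}$. Bound $\Phi$ by its supremum over $U_{y_1}$, apply~\eqref{e:bad}, and bound that supremum by $C\Phi$. This removes the factor at a cost of $Cn^{-2}$. We then do the same for $y_2,\dots,y_k$ in turn.

Since $E-\hU_w\le1$, we have $L_\by\le\hG$ entrywise. By Lemma~\ref{L:positive}(ii), the left side of~\eqref{e:fmm} is thus at most
\[
\sum_{k\ge1}(Cn^{-2})^k\,\EQ\left[\Phi\,(\hG_{t_0})^{k+1}(x,y)\right].
\]
As $(Cn^{-2})^k\le(C/n)\theta^k$, the claim follows from Lemma~\ref{L:positive}(iii).

For (ii), take $\Phi=1$ and use $|G_{\Lambda\setminus D}(x,y)|^s\le\hG(x,y)^s\le K(x,y)$.

For (i), we pass from $G$ to $\hG$ in three steps. First take $\Phi=\hG(x,y)^{-s}$, which is allowed by Lemma~\ref{L:positive}(i). By Lemma~\ref{L:positive}(iv), $\Phi\,\hG_{t_1}(x,y)\le C$. So~\eqref{e:fmm} and Markov's inequality give
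\[
\Q\left(|G(x,y)-G_{\Gamma\setminus D}(x,y)|>\tfrac16\hG(x,y)\right)\le C/n .
\]
Next, let $\check G$ be the resolvent of the restriction of $H$ to $\Gamma\setminus D$ at the real energy $E$, extended by zero. The resolvent identity and~\eqref{e:hatbounds} give
\[
|G_{\Gamma\setminus D}(x,y)-\check G(x,y)|\le C\eta\le\tfrac16\kappa^n\le\tfrac16\hG(x,y).
\]
Finally, $\hG(x,y)-\check G(x,y)$ is the weight of the walks in~\eqref{e:hatG} that meet $D$. It therefore lies between $0$ and $\sum_w\id_{\{w\in D\}}\hG(x,w)\hG(w,y)$. Using Lemma~\ref{L:positive}(i) and~\eqref{e:bad} as above, we get
\[
\EQ\left[\frac{\hG(x,y)-\check G(x,y)}{\hG(x,y)}\right]\le\frac C{n^2}\,\EQ\left[\sum_w\frac{\hG(x,w)\hG(w,y)}{\hG(x,y)}\right].
\]
By Lemma~\ref{L:positive}(iii) and (iv), $\sum_w\hG(x,w)\hG(w,y)\le n\hG_{t_1}(x,y)\le Cn\hG(x,y)$. Hence the last difference also exceeds $\frac16\hG(x,y)$ with probability at most $C/n$.
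\end{proof}

\section{Amplification by resonances}
\label{s:res}

In this section we show that when $Y_o$ is tiny, $Y_x$ is much smaller still at most of the vertices reached by the random walk in $n$ steps.

\begin{thm}
\label{T:drift}
We have
\[
\sum_{x}p_n(o,x)\,\Q\left(W_x\ge\e^{-\alpha n}W_o,\ Y_o\le\kappa^{6n}\right)\le\frac Cn .
\]
\end{thm}

Only vertices with $p_n(o,x)>0$ are considered in this section. For such $x$, let $\tau_x$ be the smallest integer power of $2$ that is at least $\e^{\alpha n}p_n(o,x)$. By~\eqref{e:heat},
\begin{equation}
\label{e:tau}
\e^{\alpha n}\kappa^n\le\tau_x\le2\e^{-19\alpha n},\qquad\sum_x\tau_x\le2\e^{\alpha n}.
\end{equation}
We say that $x$ is \emph{resonant} if the following event occurs:
\[
\sR_x=\left\{|G(x,x)|\ge\tau_x^{-1},\quad\|\phi_o^x\|\le\e^{-\alpha n}W_o,\quad1\le|G(o,x)|\le\kappa^{-n}\right\}.
\]
The middle condition says that deleting $x$ destroys nearly all of $\phi_o$. We will bound the expected number of resonant vertices from below and from above.

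\subsection{The first moment}

Let $\sA_x$ be the event that the following three conditions hold:
\begin{enumerate}[({A}1)]
\item $|U_x|\le\alpha$, and $|G(w,x)-\hG(w,x)|\le\frac12\hG(w,x)$ for $w\in\{o,x\}$;
\item $|G(o,x)|\,W_x\le\kappa^{-n}W_o$;
\item $W_x\ge\e^{-\alpha n}W_o$ and $Y_o\le\kappa^{6n}$.
\end{enumerate}

\begin{lemm}
\label{L:first}
$\Q(\sR_x)\ge c\,b^{-1}\tau_x\,\Q(\sA_x)$.
\end{lemm}

\begin{proof}
On $\sA_x$, condition (A1) and~\eqref{e:hatbounds} give
\begin{equation}
\label{e:typical}
\tfrac12\le|G(x,x)|\le C,\qquad\max\left\{\tfrac12\kappa^n,\ \tfrac14\e^{8\alpha n}\tau_x\right\}\le|G(o,x)|\le C .
\end{equation}
In particular $|\zeta_x|\le|U_x|+|G(x,x)|^{-1}\le3$. By (A2), $W_x\le2\kappa^{-2n}W_o$. So by~\eqref{e:ward} and (A3),
\[
\im\zeta_x\le4Y_x\le16\kappa^{-4n}Y_o\le16\kappa^{2n}\le\tau_x/2 .
\]
Let $J=[\re\zeta_x+\tau_x/4,\ \re\zeta_x+\tau_x/2]$. On $\sA_x$ this interval lies in $[-4,4]$, so it has $f_x$-mass at least $\tau_x/(4b)$.

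Working under $\P$, replace $U_x$ by an independent copy $U_x'$, and mark with a prime all quantities computed in the new potential. Note that $\zeta_x$, $g_x$ and $\phi_o^x$ do not change. Suppose that $\sA_x$ occurs and $U_x'\in J$. Then $\tau_x^{-1}\le|G'(x,x)|\le4\tau_x^{-1}$. By~\eqref{e:through} and~\eqref{e:typical},
\begin{equation}
\label{e:gain}
\frac c{\tau_x}\le\frac{|G'(o,x)|}{|G(o,x)|}=\frac{|G'(x,x)|}{|G(x,x)|}\le\frac8{\tau_x}.
\end{equation}
Together with~\eqref{e:typical} and~\eqref{e:tau}, this shows that $1\le|G'(o,x)|\le\kappa^{-n}$.

Put $R=G(o,x)g_x$ and $R'=G'(o,x)g_x$. Since $\|R\|=|G(o,x)|\,W_x/|G(x,x)|$, we obtain from (A2), (A3) and~\eqref{e:typical} that
\[
c\,\e^{7\alpha n}\tau_xW_o\le\|R\|\le2\kappa^{-n}W_o .
\]
By~\eqref{e:gain} and~\eqref{e:tau}, it follows that
\[
\|R'\|\ge c\,\e^{7\alpha n}W_o,\qquad\|R'\|\ge c\,\e^{19\alpha n}\|R\|,\qquad\|R'\|\le16\kappa^{-2n}W_o .
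\]
Hence $\|\phi_o^x\|\le W_o+\|R\|\le C\e^{-7\alpha n}\|R'\|$. As $\phi_o'=\phi_o^x+R'$, we conclude that $\frac12\|R'\|\le W_o'\le2\|R'\|$ and $\|\phi_o^x\|\le\e^{-\alpha n}W_o'$. Thus $\sR_x'$ occurs. Moreover $W_o'\le32\kappa^{-2n}W_o$, and therefore $(Y_o')^{-\theta}\ge cY_o^{-\theta}$.

The two potentials have the same law under $\P$, so
\[
\E\left[Y_o^{-\theta}\id_{\sR_x}\right]=\E\left[(Y_o')^{-\theta}\id_{\sR_x'}\right]\ge c\,\E\left[Y_o^{-\theta}\id_{\sA_x}\id_{\{U_x'\in J\}}\right]\ge\frac{c\,\tau_x}{4b}\,\E\left[Y_o^{-\theta}\id_{\sA_x}\right].
\]
Dividing by $u(o)$ finishes the proof.
\end{proof}

\subsection{The second moment}

For $T\in\{1,2,4,\dots\}$, put $\sR_x^T=\sR_x\cap\{T\le|G(o,x)|<2T\}$. Two independent events of probability $\tau$ would occur together with probability $\tau^2$. The next lemma says that two resonances are exponentially less likely than this, apart from an interaction term controlled by $K$. Its proof is postponed to \S\ref{s:pair}.

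\begin{lemm}
\label{L:pair}
If $x\ne y$ and $\tau_x=\tau_y=\tau$, then
\[
\Q\left(\sR_x^T\cap\sR_y^T\right)\le Cb\,\tau K(x,y)+Cb^2\e^{-\alpha n}\tau^2 .
\]
\end{lemm}

\begin{cor}
\label{C:count}
$\sum_x\Q(\sR_x)\le Cn^2b\,\e^{\alpha n/2}$.
\end{cor}

\begin{proof}
Fix $\tau$ and $T$. Let $A=\{x:\tau_x=\tau\}$ and $N=\sum_{x\in A}\id_{\sR_x^T}$. By~\eqref{e:tau}, $\tau|A|\le2\e^{\alpha n}$. On $\sR_x$ we have $|U_x-\zeta_x|\le\tau$, so $\Q(\sR_x)\le Cb\tau$ by~\eqref{e:small}. Lemma~\ref{L:pair} and~\eqref{e:Kbound} now give
\[
\EQ[N^2]\le Cb\,\tau|A|+Cb^2\e^{-\alpha n}(\tau|A|)^2\le Cb^2\e^{\alpha n}.
\]
Thus $\EQ[N]\le Cb\,\e^{\alpha n/2}$. By~\eqref{e:tau} and the definition of $\sR_x$, at most $Cn^2$ pairs $(\tau,T)$ contribute.
\end{proof}

\subsection{Proof of Theorem~\ref{T:drift}}

\begin{proof}[Proof of Theorem~\ref{T:drift}]
Since $p_n(o,x)\le\e^{-\alpha n}\tau_x$, Lemma~\ref{L:first} and Corollary~\ref{C:count} imply
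\[
\sum_xp_n(o,x)\,\Q(\sA_x)\le Cb\,\e^{-\alpha n}\sum_x\Q(\sR_x)\le Cn^2b^2\e^{-\alpha n/2}\le\frac1n .
\]
For each $x$, condition (A1) fails with $\Q$-probability at most $C/n$, by~\eqref{e:bad} and Theorem~\ref{T:green}(i). Condition (A2) fails with probability at most $Cb\kappa^n\le1/n$, by Lemma~\ref{L:crude}. The event in the theorem is (A3), so its probability is at most $\Q(\sA_x)+C/n$. Averaging over $x$ gives the result.
\end{proof}

\subsection{Proof of Lemma~\ref{L:pair}}
\label{s:pair}

\begin{proof}[Proof of Lemma~\ref{L:pair}]
Put $\varepsilon=\e^{-\alpha n}$ and define
\begin{gather*}
\sD_x=\{|U_x-\zeta_x|\le\tau\},\qquad\sI_{xy}=\{|g_x(y)|\ge1/100\},\\
\sC=\left\{\phi_o^{xy}\ne0,\quad\|\phi_o^x\|\le2\varepsilon\|\phi_o^{xy}\|,\quad|G^x(y,y)|\ge(2\tau)^{-1}\right\}.
\end{gather*}
We have $\sR_x\subset\sD_x$, and $\Q(\sD_x\mid\sF_x)\le Cb\tau$ by~\eqref{e:small}. Both $\sI_{xy}$ and $\sC$ belong to $\sF_x$. We split $\sR_x^T\cap\sR_y^T$ into two cases.

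\medskip
\noindent\textbf{Case 1. $\sI_{xy}$ or $\sI_{yx}$ occurs.} Since $g_x(y)=\sum_wG^x(y,w)P(w,x)$, Markov's inequality and Theorem~\ref{T:green}(ii) give
\[
\Q(\sI_{xy})\le C\sum_wK(y,w)P(w,x)^s\le C\kappa^{-1}(KP)(y,x)\le CK(x,y).
\]
Hence $\Q(\sD_x\cap\sI_{xy})\le Cb\tau K(x,y)$, and the same bound holds for $\sD_y\cap\sI_{yx}$. This gives the first term in the lemma.

\medskip
\noindent\textbf{Case 2. Neither $\sI_{xy}$ nor $\sI_{yx}$ occurs.} We first show that $\sC$ occurs. For $w\in\{x,y\}$, put $\psi_w=\delta_w+G^{xy}P\delta_w$ and $\chi_w=G(o,w)\psi_w$. By~\eqref{e:remove} with $B=\{x,y\}$,
\[
\phi_o=\phi_o^{xy}+\chi_x+\chi_y,\qquad g_x=\psi_x+g_x(y)\psi_y,\qquad g_y=\psi_y+g_y(x)\psi_x .
\]
Both $|G(o,x)|$ and $|G(o,y)|$ lie in $[T,2T)$. So~\eqref{e:through} becomes
\[
\phi_o-\phi_o^x=\chi_x+\beta\chi_y,\qquad\phi_o-\phi_o^y=\chi_y+\beta'\chi_x,\qquad\text{with }|\beta|,|\beta'|\le1/50 .
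\]
Recall that $\|\phi_o^x\|$ and $\|\phi_o^y\|$ are at most $\varepsilon W_o\le W_o/50$. The two identities give $\max\{\|\chi_x\|,\|\chi_y\|\}\le2W_o$. They then show that each of $\chi_x$ and $\chi_y$ is within $W_o/10$ of $\phi_o$. Therefore
\[
\|\phi_o^{xy}\|=\|\phi_o-\chi_x-\chi_y\|\ge W_o/2,
\]
which gives the first two conditions in $\sC$. For the third, use $G(x,x)g_x(y)=G(y,y)g_y(x)$ and~\eqref{e:rankone}:
\[
|G^x(y,y)|=|G(y,y)|\,|1-g_x(y)g_y(x)|\ge(2\tau)^{-1}.
\]

It remains to estimate $\Q(\sC)$. Apply~\eqref{e:rankone} at $y$ with $\Lambda=\Gamma\setminus\{x\}$. There are an $\sF_y$-measurable number $\zeta$ and an $\sF_y$-measurable vector $h$ such that
\[
G^x(y,y)=\frac1{\zeta-U_y},\qquad\phi_o^x=\phi_o^{xy}+\frac h{\zeta-U_y}.
\]
Let $B\phi_o^{xy}$ be the orthogonal projection of $h$ onto $\phi_o^{xy}$, with $B=0$ if $\phi_o^{xy}=0$. The number $B$ is $\sF_y$-measurable. On $\sC$ we have $|1+B/(\zeta-U_y)|\le2\varepsilon$ and $|\zeta-U_y|\le2\tau$, so that
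\[
|\zeta+B-U_y|\le4\varepsilon\tau .
\]
Since $\varepsilon\tau\ge\kappa^n$ by~\eqref{e:tau}, estimate~\eqref{e:small} gives $\Q(\sC)\le Cb\varepsilon\tau$. Hence $\Q(\sD_x\cap\sC)\le Cb^2\varepsilon\tau^2$, which is the second term in the lemma.
\end{proof}

\section{Spectral type}
\label{s:type}

We prove Theorem~\ref{T:quant} in \S\ref{s:max}, and the two parts of Theorem~\ref{T:main} in \S\ref{s:ac} and \S\ref{s:loc}.

\subsection{The maximum principle}
\label{s:max}

\begin{proof}[Proof of Theorem~\ref{T:quant}]
Fix $o$. By the definition of $\Q$,
\[
u(o)\,\Q(Y_o>\kappa^{6n})=\E\left[Y_o^{-\theta}\id_{\{Y_o>\kappa^{6n}\}}\right]\le\kappa^{-6}.
\]
On the event $\{W_x<\e^{-\alpha n}W_o\}$ we have $Y_x^{-\theta}\ge\e^{2\alpha}Y_o^{-\theta}$, by~\eqref{e:ward}. Theorem~\ref{T:drift} therefore gives
\begin{align*}
\sum_xp_n(o,x)u(x)&\ge\e^{2\alpha}u(o)\sum_xp_n(o,x)\,\Q\left(W_x<\e^{-\alpha n}W_o\right)\\
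&\ge\e^{2\alpha}\left((1-C/n)\,u(o)-\kappa^{-6}\right)\ \ge\ (1+\alpha)u(o)-\e^{2\alpha}\kappa^{-6}.
\end{align*}
Let $u^*=\sup_xu(x)$, which is finite by~\eqref{e:apriori}. The left side is at most $u^*$. Taking the supremum over $o$, we get $\alpha u^*\le\e^{2\alpha}\kappa^{-6}$. This is~\eqref{e:inverse}.

To obtain absolute continuity we use a moment criterion, as in Klein~\cite{K98}. Integrating over $U_x$ in~\eqref{e:rankone} gives
\[
\E\left[|G(x,x)|^{1+\theta}\mid\sF_x\right]\le2b\,(\im\zeta_x)^{-\theta}\int_\R(1+v^2)^{-(1+\theta)/2}\rd v .
\]
By~\eqref{e:ward},~\eqref{e:inverse} and Theorem~\ref{T:green}(ii) with $o=x$,
\[
\E\left[(\im\zeta_x)^{-\theta}\right]=u(x)\,\E_{\Q_x}\left[|G(x,x)|^{2\theta}\right]\le C .
\]
So $\E[Y_x^{1+\theta}]$ is bounded uniformly over $E\in I_\alpha:=(\rho+10\alpha,1-10\alpha)$ and $0<\eta\le\e^{-n^2}$. Fix a sequence $\eta_j\downarrow0$. By Fatou's lemma, almost surely
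\[
\liminf_{j\to\infty}\int_{I_\alpha}Y_x(E+\ii\eta_j)^{1+\theta}\rd E<\infty .
\]
The measures $\pi^{-1}Y_x(E+\ii\eta_j)\rd E$ converge weakly to the spectral measure of $\delta_x$. By H\"older's inequality, the restriction of that measure to $I_\alpha$ has a density $m_x\in L^{1+\theta}(I_\alpha)$.

For almost every $E$, we have $\pi^{-1}Y_x(E+\ii\eta_j)\to m_x(E)$. Fatou's lemma and~\eqref{e:inverse} then give $\E\int_{I_\alpha}m_x^{-\theta}\rd E<\infty$. Thus almost surely $m_x>0$ almost everywhere on $I_\alpha$. Since $\Gamma$ is countable, these conclusions hold for all $x$ simultaneously.
\end{proof}

\subsection{Proof for absolute continuity}
\label{s:ac}

Return to the setting of Theorem~\ref{T:main}, and put
\[
P=1+\frac{\Delta}{2d_*},\qquad\kappa=\frac1{2d_*},\qquad\sigma=\frac\lambda{2d_*},\qquad U=-\sigma V .
\]
Then $P$ is symmetric, irreducible and stochastic, and its nonzero entries are at least $\kappa$. The spectrum of $-\Delta$ lies in $[E_0,2d_*]$, so $\rho=1-E_0/(2d_*)$. We have $H_\lambda=2d_*(1-P-U)$. Under this affine map the energy ranges $(0,E_0)$ and $(-\infty,0)$ for $H_\lambda$ become $(\rho,1)$ and $(1,\infty)$ for $P+U$. By~\eqref{e:law}, for $\sigma\le1$ the density $f_x(v)=\sigma^{-1}f(-v/\sigma)$ of $U_x$ satisfies
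\begin{equation}
\label{e:scaled}
C_0^{-1}\exp\left(-|v|^a\sigma^{-a}\right)\le f_x(v)\le C_0\min\left\{\sigma^{-1},\ \sigma^{10a}|v|^{-1-10a}\right\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Choose $\alpha>0$ so that the image of $I$ lies in $(\rho+10\alpha,1-10\alpha)$, and take $n=\lfloor\sigma^{-3a}\rfloor$. As $\sigma\to0$, we have $n\to\infty$, $\sigma^{-a}=o(\sqrt n)$, $\log(1/\sigma)=o(\sqrt n)$ and $\sigma^{10a}=o(n^{-3})$. So~\eqref{e:scaled} implies~\eqref{e:dens} once $\lambda$ is below a threshold that depends only on $d_*,\alpha,a,C_0$. Now apply Theorem~\ref{T:quant}.
\end{proof}

\subsection{Proof for localization}
\label{s:loc}

We use the criterion of Simon and Wolff~\cite{SW86} in the following form. Suppose that the $U_y$ are independent and have densities. If $\sup_{\eta>0}\|(E+\ii\eta-P-U)^{-1}\delta_x\|<\infty$ almost surely for almost every $E$ in an interval, then the spectral measure of $\delta_x$ is almost surely pure point in that interval.

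\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
Keep the notation of \S\ref{s:ac}, now allowing $\rho=1$. It suffices to treat the energies $E\ge1+2\alpha$ for a fixed $\alpha>0$. Put $r=(1+\alpha)^{-1}$, and in this proof let $s\in(0,1)$ be a fixed number with $r^s\kappa^{s-1}<1$.

Lemma~\ref{L:saw} applies. Both $L_\by$ and $|G_{\Lambda\setminus D}|$ are bounded entrywise by $L=\sum_{m\ge0}r^{m-1}P^m$. Since $p_m(x,y)^s\le\kappa^{(s-1)m}p_m(x,y)$,
\[
B:=\sup_x\sum_yL(x,y)^s\le\sum_{m\ge0}r^{s(m-1)}\kappa^{(s-1)m}<\infty .
\]
By~\eqref{e:scaled}, the quantity $\gamma:=\sup_{\xi\in\C}\int_{|v|>\alpha}|v-\xi|^{-s}f_x(v)\rd v$ tends to $0$ with $\lambda$. Take $\lambda$ so small that $\gamma B\le1/2$. Integrating $U_{y_1},\dots,U_{y_k}$ in turn, as in the proof of Theorem~\ref{T:green} but under $\P$, we obtain
\[
\E[W_x^s]\le\sum_y\E\left[|G(x,y)|^s\right]\le\sum_{k\ge0}\gamma^kB^{k+1}\le2B
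\]
for all $\eta>0$. By the spectral theorem, $W_x$ increases as $\eta$ decreases. Hence $\sup_{\eta>0}W_x<\infty$ almost surely, and the criterion applies.
\end{proof}

\begin{remark}
Part (ii) is not vacuous, because the spectrum is almost surely the whole line. Indeed, fix $E\in\R$ and $\varepsilon>0$. By independence there is almost surely a vertex $x$ with $|U_x+P(x,x)-E|\le\varepsilon$ and $|U_y-E|\ge1/\varepsilon$ for all its neighbours $y$. The vector $\varphi=\delta_x+\sum_{y\sim x}P(y,x)(E-U_y)^{-1}\delta_y$ then satisfies $\|(P+U-E)\varphi\|\le2\varepsilon\|\varphi\|$.
\end{remark}

\end{document}
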